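\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb,amsthm,mathtools,mathrsfs,framed,enumerate}
\usepackage[colorlinks=true]{hyperref}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\wh{\widehat}
\def\e{\mathrm e}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\B}{\mathsf B}
\newcommand{\Sh}{\mathcal S}
\newcommand{\partitions}{\mathscr P}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Exact diagonalization of the quantum KdV hierarchy}
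\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the spectral problem for the quantum Korteweg--de Vries hierarchy of Buryak and Rossi at every nonzero complex value of the dispersion parameter.
The common eigenvectors of weight $n$ are given by a closed formula in $n$ numbers subject to algebraic Bethe equations, and the eigenvalues are universal polynomials in the power sums of these numbers.
Once limits of solutions are included, every eigenvector is obtained exactly once.
We also prove a determinant formula for the norms.
As applications, the joint spectrum is simple for all real values of the dispersion, and the number in the genus conjecture of Ruzza and Yang is the arithmetic genus of the joint spectral curve.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Quantum KdV Hamiltonians}

Buryak and Rossi~\cite{BR} used double ramification cycles to attach a family of commuting operators to any cohomological field theory.
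For the trivial theory, these operators quantize the Korteweg--de Vries (KdV) hierarchy in its first Poisson structure.
The purpose of this paper is to diagonalize them.

Let $\B=\C[p_1,p_2,\dots]=\bigoplus_{n\geq0}\B_n$, where $p_a$ has weight $a$.
The monomials $p_\mu=\prod_ip_{\mu_i}$, with $\mu$ in the set $\partitions_n$ of partitions of $n$, form a basis of $\B_n$.
For $a>0$ put $\omega_a=p_a$ and $\omega_{-a}=a\,\partial/\partial p_a$.
Let $\langle\ ,\ \rangle$ be the symmetric bilinear form with $\langle1,1\rangle=1$ for which $\omega_{-a}$ is adjoint to $\omega_a$.
The \emph{quantum KdV Hamiltonians} are
\be\label{eq:G}
\wh G_k=\sum_{\substack{g,m\geq0\\2g-1+m>0}}\frac1{m!}\sum_{\substack{a_1,\dots,a_m\neq0\\a_1+\dots+a_m=0}}\biggl(\int_{\mathrm{DR}_g(0,a_1,\dots,a_m)}\psi_1^k\sum_{j=0}^g\epsilon^j\lambda_j\biggr)\,{:}\,\omega_{a_1}\cdots\omega_{a_m}{:}\qquad(k\geq0),
\ee
where the normal ordering puts derivatives on the right and $\epsilon$ is the dispersion parameter.
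They preserve each $\B_n$ and commute with each other~\cite{BR}.
The first two are $\wh G_0=\sum_aap_a\frac{\partial}{\partial p_a}-\frac1{24}$ and
\be\label{eq:G1}
\begin{gathered}
\wh G_1=C+\frac{\epsilon}{12}A+\frac\epsilon{2880},\\
C=\frac12\sum_{a,b\geq1}\bigl(\omega_{a+b}\omega_{-a}\omega_{-b}+\omega_a\omega_b\omega_{-a-b}\bigr),\qquad A=\sum_{a\geq1}a^3p_a\frac{\partial}{\partial p_a}.
\end{gathered}
\ee
The normalization is that of~\cite{IR2}.
We have set $\hbar=1$ and $\omega_0=0$, which loses nothing, as explained there.

\subsection{Spectral problem}

At $\epsilon=0$, Dubrovin~\cite{Dub} proved that the common eigenvectors are the Schur functions.
For $\epsilon\neq0$, the problem has been studied through power series in $\epsilon$.
Ruzza and Yang~\cite{RY} showed that each Schur function deforms to a formal common eigenvector.
Van Ittersum and Ruzza proved that the $q$-traces of the Hamiltonians are quasimodular~\cite{IR1}, and then computed the eigenvalues and eigenvectors to first order in $\epsilon$~\cite{IR2}.

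Here $\epsilon$ is a complex number, and the eigenvalues are algebraic functions of it.
Following Dubrovin, Ruzza and Yang consider the \emph{spectral curves}
\be\label{eq:curves}
\det\nolimits_{\B_n}\bigl(E-\wh G_k(\epsilon)\bigr)=0\qquad(n,k\geq1).
\ee
They conjecture that these are irreducible of geometric genus
\be\label{eq:genus}
g_n=(n-1)\,|\partitions_n|+1-\sum_{\mu\in\partitions_n}\ell(\mu),
\ee
where $\ell(\mu)$ is the number of parts of $\mu$.

\subsection{Results}

Call $x=(x_1,\dots,x_n)\in\C^n$ \emph{admissible} if $x_i-x_j\notin\{0,\pm1\}$ for $i\neq j$.
Our \emph{Bethe equations} are
\be\label{eq:Bethe}
\epsilon^2x_i=\sum_{j\neq i}\varphi(x_i-x_j)\quad(1\leq i\leq n),\qquad\varphi(z)=\frac1{z-1}-\frac2z+\frac1{z+1}.
\ee
Define symmetric rational functions $F_k$ and the \emph{Bethe vector} $\Psi(x;\epsilon)\in\B_n$ by
\be\label{eq:Psi}
F_k(x_1,\dots,x_k)=\sum_{\sigma\in\mathfrak S_k}\prod_{i=1}^{k-1}\frac1{x_{\sigma(i+1)}-x_{\sigma(i)}-1},\qquad
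\Psi(x;\epsilon)=\sum_\pi\prod_{I\in\pi}\epsilon\,F_{|I|}(x_I)\,p_{|I|}.
\ee
Here $\pi$ runs over the set partitions of $\{1,\dots,n\}$, and $x_I=(x_i)_{i\in I}$.
The coefficient of $p_1^n$ in $\Psi$ is $\epsilon^n$, so $\Psi\neq0$ when $\epsilon\neq0$.
We write $T_j=\sum_ix_i^j$; in particular $T_0=n$.

\begin{framed}
\begin{theorem}\label{thm:1}
For each $k\geq0$ there is a polynomial
\be\label{eq:Ek}
\mathcal E_k=\frac{\epsilon^k}{(2k-1)!!}\,T_{2k}+\bigl(\text{an element of }\Q[\epsilon^{\pm1}][T_0,T_2,\dots,T_{2k-2}]\bigr)
\ee
such that, for all $n\geq1$, all $\epsilon\in\C^*$ and all admissible solutions $x$ of Eq.~\eqref{eq:Bethe},
\be\label{eq:eigen}
\wh G_k(\epsilon)\,\Psi(x;\epsilon)=\mathcal E_k(x)\,\Psi(x;\epsilon).
\ee
\end{theorem}
\end{framed}

The proof gives a finite procedure for computing $\mathcal E_k$.
For instance,
\be\label{eq:E12}
\mathcal E_1=\epsilon\Bigl(T_2+\frac n{12}+\frac1{2880}\Bigr),\qquad
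\mathcal E_2=\epsilon^2\Bigl(\frac{T_4}3+\frac{T_2}6+\frac n{240}\Bigr)+\frac{n^2}6-\frac n8+\langle1,\wh G_2\,1\rangle.
\ee

\begin{example}
For $n=3$ and $x=(-a,0,a)$, the Bethe equations and the Bethe vector become
\[
\epsilon^2a^2=\frac2{a^2-1}+\frac1{4a^2-1},\qquad\epsilon^{-3}\Psi=p_1^3+2\epsilon a^2\,p_2p_1+\frac{2a^2}{a^2-1}\,p_3.
\]
The equation is cubic in $a^2$, in agreement with $\dim\B_3=3$.
\end{example}

Our second result says that no eigenvector is missed, whatever the value of $\epsilon$.
For this to hold, the $x_i$ must be allowed to collide (see Example~\ref{ex:collision}).
Consider the deformed equations
\be\label{eq:Bethet}
\epsilon^2(x_i+tx_i^2)=\sum_{j\neq i}\varphi(x_i-x_j)\qquad(1\leq i\leq n).
\ee
A \emph{Bethe configuration} at $\epsilon$ is a point $x\in\C^n/\mathfrak S_n$ which is the limit of admissible solutions $x^{(r)}$ of Eq.~\eqref{eq:Bethet} with parameters $(\epsilon_r,t_r)\to(\epsilon,0)$.
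Admissible solutions of Eq.~\eqref{eq:Bethe} are examples.

\begin{framed}
\begin{theorem}\label{thm:2}
Let $n\geq1$ and $\epsilon\in\C^*$.
\begin{enumerate}[{\upshape(i)}]
\item For each Bethe configuration $x$, the limit $\Psi(x;\epsilon)=\lim_r\Psi(x^{(r)};\epsilon_r)$ exists, does not depend on the approximating sequence, and satisfies Eq.~\eqref{eq:eigen}.
\item The map $x\mapsto\C\,\Psi(x;\epsilon)$ is a bijection from the Bethe configurations to the common eigenspaces of the $\wh G_k(\epsilon)$ in $\B_n$. In particular, these eigenspaces are one-dimensional.
\item Every Bethe configuration is invariant under $x\mapsto-x$.
\end{enumerate}
\end{theorem}
\end{framed}

The third result is a norm formula of Gaudin type.

\begin{framed}
\begin{theorem}\label{thm:3}
For every admissible solution $x$ of Eq.~\eqref{eq:Bethe},
\be
\bigl\langle\Psi(x;\epsilon),\Psi(x;\epsilon)\bigr\rangle=\det_{1\leq i,j\leq n}\frac{\partial}{\partial x_j}\Bigl(\epsilon^2x_i-\sum_{l\neq i}\varphi(x_i-x_l)\Bigr).
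\ee
\end{theorem}
\end{framed}

We record two applications.

\begin{corollary}\label{cor:real}
For all real $\epsilon\neq0$, and for all but finitely many complex $\epsilon$, there are exactly $|\partitions_n|$ Bethe configurations, and their Bethe vectors are an orthogonal basis of $\B_n$.
The joint spectrum is simple at every real $\epsilon$, and the lines spanned by the Schur functions continue analytically, as common eigenspaces, along the whole real axis.
\end{corollary}

\begin{corollary}\label{cor:genus}
Let $\mathcal A_n$ be the $\C[\epsilon]$-algebra generated by the $\wh G_k$ on $\B_n[\epsilon]$.
Then $\operatorname{Spec}\mathcal A_n$ is a dense open subset of a reduced connected projective curve $\Sigma_n$ of arithmetic genus $g_n$.
For each $k\geq1$, the geometric genera of the irreducible components of the curve~\eqref{eq:curves} add up to at most $g_n$.
If the determinant in Eq.~\eqref{eq:curves} is irreducible, equality holds if and only if $\Sigma_n$ is smooth.
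\end{corollary}

\subsection{Further comments and open questions}

The closest earlier work concerns the quantum intermediate long wave (ILW) hierarchy and its $q$-deformation.
Bethe equations for these models appear in~\cite{Lit,FJMM}, and Bethe vectors in~\cite{FJMM,AO,LV}.
For ILW as a double ramification hierarchy, see~\cite{BR,BH}.
KdV is a singular limit of ILW, in which the Bethe roots go to infinity.
One can guess Eq.~\eqref{eq:Bethe} by taking this limit formally, but our proofs do not use the ILW results.
The quantization of the second Poisson structure of KdV~\cite{BLZ,MR} is a different family of operators.

From Feigin, Jimbo, Miwa and Mukhin~\cite{FJMM} we take the idea of realizing a Hamiltonian as multiplication by a symmetric polynomial on a quotient of a shuffle algebra.
That paper assumes generic parameters, treats one Hamiltonian with simple spectrum, and leaves completeness aside.
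We need all values of $\epsilon$, and we do not know that $\wh G_1$ alone has simple spectrum, even generically.
We pass from $\wh G_1$ to the whole hierarchy by a quantum version of the nondegeneracy of the Birkhoff normal form of KdV~\cite{KP}.

Our cyclic vector argument adapts the description of the cohomology of the Hilbert scheme by Lehn and Sorger~\cite{LS}.
Deducing simple spectrum from cyclicity follows Mukhin, Tarasov and Varchenko~\cite{MTV}.
The residue computation behind Theorem~\ref{thm:3} is modeled on the use of hyperplane arrangements in the Gaudin model~\cite{SV,Var}.

\begin{remark}
Eq.~\eqref{eq:Bethe} describes the critical points of $\e^{\epsilon^2T_2/2}\prod_{i<j}\frac{(x_i-x_j)^2}{(x_i-x_j)^2-1}$.
For imaginary $x$ this is the integrand of Hoppe's matrix model~\cite{KKN}.
Thus the complex saddle points of that model, at finite matrix size, are eigenvectors of quantum KdV.
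If we put $x=\epsilon^{-1/2}y$ and let $\epsilon\to0$, the equations become $y_i=\sum_{j\neq i}2(y_i-y_j)^{-3}$, which Oblomkov~\cite{Obl} solved in terms of Wronskians of Hermite polynomials.
\end{remark}

Three questions are not settled here.
We do not prove the irreducibility and smoothness needed to complete the conjecture of~\cite{RY}.
We do not know whether all Bethe configurations are admissible for generic $\epsilon$.
Finally, we give no closed generating series for the polynomials $\mathcal E_k$.

\subsection*{Outline of the rest of the paper}

Section~\ref{sec:ops} establishes the facts on differential operators that we need.
In Section~\ref{sec:shuffle} we study an algebra generated by the functions $F_k$ and their multiples.
Theorems~\ref{thm:1} and~\ref{thm:2} and the corollaries are proved in Section~\ref{sec:complete}, and Theorem~\ref{thm:3} in Section~\ref{sec:norm}.

\section{The Hamiltonians as differential operators}\label{sec:ops}

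Let $\mathcal D$ be the algebra of weight-preserving differential operators of finite order on $\B$.
Its elements are the sums $\sum_\beta c_\beta\prod_i\omega_{-\beta_i}$ over partitions $\beta$ of bounded length, with $c_\beta\in\B_{|\beta|}$.

\subsection{A cyclic vector}

The \emph{rank} of $p_\mu$ is $\rk\mu=|\mu|-\ell(\mu)$.
The operator
\be
L_k=\frac1{(k+1)!}\sum_{a_0,\dots,a_k\geq1}\omega_{a_0+\dots+a_k}\,\omega_{-a_0}\cdots\omega_{-a_k}
\ee
merges $k+1$ parts into one, and so raises the rank by $k$.
We say that $K$ has \emph{leading part} $L_k$ if $K-L_k$ raises the rank by at most $k-1$.

\begin{lemma}\label{lem:G}
The operator $\wh G_k$ lies in $\mathcal D[\epsilon]$, has rational coefficients and is symmetric.
Its coefficient of $\epsilon^j$ raises the rank by at most $k-j$.
For $k\geq1$ it has leading part $L_k$.
\end{lemma}
\begin{proof}
Symmetry holds because the double ramification cycle is even in the $a_i$ (see also~\cite{RY}).
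A nonzero term of Eq.~\eqref{eq:G} has $k+j=2g-2+m$ and $j\leq g$, hence $m\leq k-j+2$.
If $m>0$, some $a_i$ is positive, so the term raises the rank by at most $m-2\leq k-j$.
If $m=0$, then $j\leq g-1$, since $\mathrm{DR}_g(0)=(-1)^g\lambda_g$ and $\lambda_g^2=0$; this gives $j\leq k$.
For $k\geq1$, the rank goes up by $k$ only if $j=g=0$, $m=k+2$ and exactly one $a_i$ is positive.
The integral is then $1$, and these terms add up to $L_k$.
\end{proof}

An element of $\mathcal D$ sends $f\e^{p_1}$, with $f$ a polynomial, to an expression of the same form.

\begin{lemma}\label{lem:cyclic}
Let $K_0=L_0$, and for $k\geq1$ let $K_k\in\mathcal D[\epsilon^{\pm1}]$ have rational coefficients and leading part $L_k$.
Assume that the $K_k$ commute, and give $K_k$ degree $k$.
For every partition $\mu$ there is a polynomial $P_\mu$ over $\Q[\epsilon^{\pm1}]$, of degree at most $\rk\mu$, with
\[
p_\mu\,\e^{p_1}=P_\mu(K_0,K_1,\dots)\,\e^{p_1}.
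\]
In particular, $p_1^n$ is a cyclic vector in $\B_n$ for the $K_k$, at every $\epsilon\neq0$.
\end{lemma}
\begin{proof}
Write monomials as $p_1^mp_\nu$, where $\nu$ has no part $1$, and compare them by the lexicographic order on $(\rk\nu,\ell(\nu),m)$.
For $k\geq1$, the operator $L_k$ increases the number of parts larger than $1$ only when all the merged parts equal $1$.
Moreover, $L_0(f\e^{p_1})=(p_1f+L_0f)\e^{p_1}$.
Therefore
\be\label{eq:triangular}
K_0^m\prod_iK_{\nu_i-1}\;\e^{p_1}=\Bigl(\frac{p_1^mp_\nu}{\prod_i\nu_i!}+\text{lower monomials}\Bigr)\e^{p_1},
\ee
and the first claim follows by induction.
For the second, take the component of weight $n=|\mu|$.
\end{proof}

\subsection{Operators commuting with the first Hamiltonian}

\begin{proposition}\label{prop:centralizer}
Let $K\in\mathcal D[\epsilon^{\pm1}]$ be nonzero and commute with $\wh G_1$.
Then the coefficient $K^{\rm top}$ of the highest power of $\epsilon$ in $K$ is diagonal in the basis $p_\mu$.
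\end{proposition}
\begin{proof}
Put $\delta=12/\epsilon$.
We may assume $K=K^{\rm top}+O(\delta)$, and we know that $K$ commutes with $A+\delta C$.
The operator
\[
U=\frac16\sum_{a,b\geq1}\frac{\omega_{a+b}\omega_{-a}\omega_{-b}-\omega_a\omega_b\omega_{-a-b}}{ab(a+b)}
\]
satisfies $[A,U]=C$.
Hence $\e^{\delta U}(A+\delta C)\e^{-\delta U}=A+\frac12\delta^2[U,C]+O(\delta^3)$ on each $\B_n$, and this commutes with $\e^{\delta U}K\e^{-\delta U}$.
At order $\delta^0$ we get $[A,K^{\rm top}]=0$.
Projecting the relation at order $\delta^2$ to the kernel of the diagonalizable map $\operatorname{ad}A$, we get $[N,K^{\rm top}]=0$, where $N$ is the projection of $\frac12[U,C]$.

The operator $[U,C]$ is a sum of quadratic and quartic normally ordered monomials of weight zero.
The quadratic ones are diagonal.
On ${:}\,\omega_a\omega_b\omega_c\omega_d\,{:}$ the map $\operatorname{ad}A$ acts by
\[
a^3+b^3+c^3+d^3=-3(a+b)(a+c)(b+c),
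\]
which vanishes only if the indices cancel in pairs.
Thus $N$ is diagonal, with entries $N_\mu=\sum_\nu C_{\mu\nu}C_{\nu\mu}/(A_\mu-A_\nu)$, where $\nu$ is obtained from $\mu$ by joining two parts or cutting one.

Let $m_a$ be the multiplicity of $a$ in $\mu$.
For $a<b$, joining $a,b$ and cutting $a+b$ into $a,b$ together contribute
\[
\tfrac13\bigl(m_{a+b}(m_a+1)(m_b+1)-m_am_b(m_{a+b}+1)\bigr)=\tfrac13\bigl(m_{a+b}(m_a+m_b+1)-m_am_b\bigr).
\]
For $a=b$ the contribution is
\[
\tfrac1{12}\bigl(m_{2a}(m_a+2)(m_a+1)-m_a(m_a-1)(m_{2a}+1)\bigr)=\tfrac1{12}\bigl(m_{2a}(4m_a+2)-m_a(m_a-1)\bigr).
\]
All products $m_am_b$ with $a\neq b$ cancel in the sum, leaving
\be
N(m)=\frac1{12}\sum_{a\geq1}\bigl((2a-1)m_a-m_a^2\bigr).
\ee

Now fix $L$ and $0\neq d\in\Z^L$.
For $m\in\Z_{\geq0}^L$, let $c_d(m)$ be the coefficient of $\prod_ap_a^{m_a+d_a}$ in $K^{\rm top}\prod_ap_a^{m_a}$.
Since $K^{\rm top}$ has finite order, $c_d$ is a polynomial in $m$.
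The relation $[N,K^{\rm top}]=0$ gives $c_d(m)\bigl(N(m+d)-N(m)\bigr)=0$ for all $m$.
The second factor is a nonzero polynomial, so $c_d=0$.
\end{proof}

\section{A shuffle algebra}\label{sec:shuffle}

\subsection{Sums over paths}

For symmetric rational functions $f$ and $g$ in $a$ and $b$ variables, define
\be
f*g=\sum_{I\sqcup J}f(x_I)g(x_J),\qquad\{f,g\}=\sum_{I\sqcup J}f(x_I)g(x_J)\sum_{u\in I,\,v\in J}\varphi(x_u-x_v),
\ee
where $I\sqcup J=\{1,\dots,a+b\}$ and $|I|=a$.
The product $*$ is commutative and associative.
The bracket is a derivation of $*$ in each argument, and multiplication by $T_j$ is a derivation of both operations.

Write $d_a=x_{a+1}-x_a-1$, and let $\Sym$ be the sum over all permutations of the variables.
For a polynomial $g$ in $k\geq1$ variables put
\[
[g]_k=\Sym\frac{g}{d_1\cdots d_{k-1}}.
\]
These functions form a finitely generated module $\Sh_k$ over $\C[x_1,\dots,x_k]^{\mathfrak S_k}$.
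We set $\Sh_0=\C$.
Cancelling one denominator cuts a path in two:
\be\label{eq:cut}
\bigl[d_a\,g'(x_1,\dots,x_a)\,g''(x_{a+1},\dots,x_{a+b})\bigr]_{a+b}=[g']_a*[g'']_b.
\ee
Hence $\Sh=\bigoplus_k\Sh_k$ is an algebra.

Let $\bar x$ be the mean of the variables, and put $F_k^{(j)}=\bar x^jF_k$.
By a \emph{word} we mean a product $F_{k_1}^{(j_1)}*\dots*F_{k_l}^{(j_l)}$.
Its \emph{length} is $l$ and its \emph{height} is $j_1+\dots+j_l$.
The next lemma shows that words span $\Sh$.

\begin{lemma}\label{lem:words}
Let $\deg g\leq h$, and put $g^\circ(c)=g\bigl(c-\frac{k-1}2,c-\frac{k-3}2,\dots,c+\frac{k-1}2\bigr)$.
Then $[g]_k-g^\circ(\bar x)F_k$ is a linear combination of words of length $s+1$ and height at most $h-s$, for various $s\geq1$.
\end{lemma}
\begin{proof}
The functions $\bar x,d_1,\dots,d_{k-1}$ are affine coordinates.
So $g=g^\circ(\bar x)+\sum_ad_ag_a$ with $\deg g_a\leq h-1$.
Expand each $g_a$ in monomials, apply Eq.~\eqref{eq:cut}, and use induction on $k$.
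\end{proof}

For $g=T_2$ we need the exact expansion.
It contains the dispersion term and the cutting term of $\wh G_1$.

\begin{lemma}\label{lem:T2}
We have
\be\label{eq:T2}
T_2F_k=kF_k^{(2)}+\frac{k^3-k}{12}F_k+\frac12\sum_{a+b=k}ab\,F_a*F_b.
\ee
\end{lemma}
\begin{proof}
From $x_i-\bar x=i-\frac{k+1}2+\sum_{a<i}d_a-\sum_a\frac{k-a}kd_a$ we obtain
\be\label{eq:variance}
T_2-k\bar x^2=\frac{k^3-k}{12}+\sum_aa(k-a)d_a+\sum_a\frac{a(k-a)}kd_a^2+2\sum_{a<a'}\frac{a(k-a')}kd_ad_{a'}.
\ee
The same formula for $i=1$ and $i=k$, together with Eq.~\eqref{eq:cut}, gives
\[
[x_1]_k=F_k^{(1)}-\tfrac{k-1}2F_k-W_k,\qquad[x_k]_k=F_k^{(1)}+\tfrac{k-1}2F_k+W_k,\qquad W_k=\tfrac12\sum_{a+b=k}F_a*F_b.
\]
Thus, for $a+b=k$,
\begin{align*}
[d_a^2]_k&=F_a*[x_1]_b-[x_a]_a*F_b-F_a*F_b\\
&=F_a*F_b^{(1)}-F_a^{(1)}*F_b-\tfrac k2F_a*F_b-F_a*W_b-W_a*F_b.
\end{align*}
Apply $[\,\cdot\,]_k$ to Eq.~\eqref{eq:variance}.
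The first sum gives $\sum ab\,F_a*F_b$.
The second gives
\[
-\frac12\sum_{a+b=k}ab\,F_a*F_b-\frac1k\sum_{a+b+c=k}a(b+c)\,F_a*F_b*F_c.
\]
The third gives $\frac2k\sum_{a+b+c=k}ac\,F_a*F_b*F_c$.
The triple products cancel by symmetry.
\end{proof}

\subsection{The bracket}

\begin{lemma}\label{lem:bracket}
We have $\{F_a^{(i)},F_b^{(j)}\}=[q]_{a+b}$ for a homogeneous polynomial $q$ of degree $i+j-1$, with rational coefficients, such that $q(1,\dots,1)=ib-ja$.
{\upshape(}For $i=j=0$ this means $q=0$.{\upshape)}
In particular, $\Sh$ is closed under the bracket, and $\{F_a^{(1)},F_b\}=bF_{a+b}$.
\end{lemma}
\begin{proof}
Put $e_{uv}=1/(x_v-x_u-1)$, allowing $u=v$, and put $e(\tau)=\prod_ue_{u\tau(u)}$ for a permutation $\tau$.
For the cycle $c=(1\,2\cdots k)$ we have $\sum_u1/e_{uc(u)}=-k$.
It follows that
\be\label{eq:cycle}
\Sym\bigl(g\,e(c)\bigr)=-[g^{\rm cyc}]_k,
\ee
where $g^{\rm cyc}$ is the average of the polynomial $g$ over cyclic shifts of the variables.

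Now let $k=a+b$, $I=\{1,\dots,a\}$ and $J=\{a+1,\dots,k\}$.
Put $\tau=(1\cdots a)(a+1\cdots k)$, $u^+=\tau(u)$, and $g=\bar x_I^{\,i}\,\bar x_J^{\,j}$.
By Eq.~\eqref{eq:cycle} applied to both cycles of $\tau$,
\be\label{eq:br1}
\{F_a^{(i)},F_b^{(j)}\}=\Sym\Bigl(g\,e(\tau)\sum_{u\in I,\,v\in J}\varphi(x_u-x_v)\Bigr).
\ee
For $u\in I$ and $v\in J$, let $\tau_{uv}$ be the $k$-cycle obtained from $\tau$ by exchanging the images of $u$ and $v$.
Then
\[
\frac{e(\tau_{uv})}{e(\tau)}=\frac{e_{uv^+}e_{vu^+}}{e_{uu^+}e_{vv^+}}=1+(x_v-x_u)(x_{v^+}-x_{u^+})\,e_{uv^+}e_{vu^+}.
\]
Since $1/e_{uv^+}-1/e_{vu^+}=(x_v-x_u)+(x_{v^+}-x_{u^+})$, this implies
\[
\frac{e(\tau_{uv})}{e(\tau)}\Bigl(\frac1{x_v-x_u}+\frac1{x_{v^+}-x_{u^+}}\Bigr)=\frac1{x_v-x_u}+\frac1{x_{v^+}-x_{u^+}}+e_{vu^+}-e_{uv^+}.
\]
The sum of the right-hand sides over $u$ and $v$ is $\sum\varphi(x_u-x_v)$.
Substitute this in Eq.~\eqref{eq:br1}.
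All pairs $(u,v)$ contribute equally under $\Sym$, because the two cycles can be rotated independently.
Taking $(u,v)=(a,k)$, we find
\[
\{F_a^{(i)},F_b^{(j)}\}=ab\,\Sym\Bigl(e(c)\Bigl(\frac g{x_k-x_a}+\frac g{x_{a+1}-x_1}\Bigr)\Bigr)=ab\,\Sym\Bigl(e(c)\,\frac{g-\tilde g}{x_{a+1}-x_1}\Bigr).
\]
Here we shifted the variables cyclically in the first fraction, and $\tilde g$ is $g$ with $x_1$ and $x_{a+1}$ exchanged.
By Eq.~\eqref{eq:cycle}, we can take $q=ab\bigl(\frac{g-\tilde g}{x_1-x_{a+1}}\bigr)^{\rm cyc}$.
Its value at $(1,\dots,1)$ is $ab\,(i/a-j/b)$.
\end{proof}

\subsection{Reduction modulo the Bethe equations}

Let $\gamma$ and $t$ be variables, and set
\[
\beta_i=x_i+tx_i^2-\gamma\sum_{j\neq i}\varphi(x_i-x_j).
\]
For $\gamma=\epsilon^{-2}$, Eq.~\eqref{eq:Bethet} reads $\beta_1=\dots=\beta_n=0$.
Since $\varphi$ is odd, for $f\in\Sh_a$ and $g\in\Sh_{n-a}$ we have
\be\label{eq:relations}
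\bigl((T_1+tT_2)f\bigr)*g-\gamma\{f,g\}=\sum_{I\sqcup J}f(x_I)g(x_J)\sum_{i\in I}\beta_i.
\ee
Let $\mathcal M_n$ be the quotient of $\Sh_n[\gamma,t]$ by the $\C[\gamma,t]$-span of these elements.
The span is stable under the derivations $T_j$.
Hence $\mathcal M_n$ is a finitely generated module over
\[
\mathcal O_n=\C[\gamma,t][x_1,\dots,x_n]^{\mathfrak S_n}.
\]
We write $\equiv$ for equality in $\mathcal M_n/t\mathcal M_n$.

Let $\iota\colon\B\to\Sh$ be the algebra homomorphism $p_k\mapsto kF_k$.
For $\mu\in\partitions_n$, let $x^\mu\in\C^n/\mathfrak S_n$ be the union of the \emph{strings} $\bigl(-\frac{k-1}2,-\frac{k-3}2,\dots,\frac{k-1}2\bigr)$, one for each part $k$ of $\mu$.
These points are pairwise distinct: the multiplicity of $k$ in $\mu$ is that of $\frac{k-1}2$ in $x^\mu$ minus that of $\frac{k+1}2$.

\begin{proposition}\label{prop:reduction}
The map $\iota\colon\B_n[\gamma]\to\mathcal M_n/t\mathcal M_n$ is surjective.
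There are operators $R_{j;r,s}\in\mathcal D$ with rational coefficients, raising the rank by exactly $r-s$, such that
\be\label{eq:R}
T_j\,\iota(f)\equiv\sum_{\substack{r,s\geq0\\2r+s\leq j}}\gamma^r\,\iota(R_{j;r,s}f)\qquad(f\in\B).
\ee
They satisfy
\be\label{eq:Rspecial}
R_{j;0,0}\,p_\mu=T_j(x^\mu)\,p_\mu,\qquad R_{2k;k,0}=(2k-1)!!\,L_k,\qquad R_{2;0,1}=C-L_1,\qquad R_{2;0,2}=0.
\ee
\end{proposition}
\begin{proof}
Let $w$ be a word of length $l$ and height $h$.
We claim that
\[
w*\iota(f)\equiv\sum_{2r+s\leq h}\gamma^r\iota(R^w_{r,s}f)\qquad(f\in\B),
\]
where $R^w_{r,s}$ is a differential operator of order at most $r$ which changes the number of parts by $l+s-r$.
For $h=0$ a multiplication operator will do.
Otherwise write $w=F_a^{(i)}*w'$ with $i\geq1$.
Since $aF_a^{(i)}=T_1F_a^{(i-1)}$, Eq.~\eqref{eq:relations} and the Leibniz rule give
\be\label{eq:step}
w*\iota(f)\equiv\frac\gamma a\{F_a^{(i-1)},w'\}*\iota(f)+\frac\gamma a\sum_{b\geq1}w'*\{F_a^{(i-1)},F_b\}*\iota(\omega_{-b}f).
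\ee
By Lemmas~\ref{lem:words} and~\ref{lem:bracket}, the factors in front of $\iota(f)$ and $\iota(\omega_{-b}f)$ are combinations of words of height at most $h-2-s$, for various $s\geq0$.
Their lengths are $l-1+s$ and $l+s$, respectively.
The claim follows by induction on $h$.
Taking $f=1$ proves surjectivity.

Next, $T_j\iota(f)=\sum_a(T_jF_a)*\iota(\omega_{-a}f)$.
Expanding $T_jF_a$ by Lemma~\ref{lem:words} and applying the claim gives Eq.~\eqref{eq:R}.
Each use of Eq.~\eqref{eq:step} produces a factor $\gamma$.
So $R_{j;0,0}$ comes only from the terms $T_j^\circ(0)F_a$, which proves the first formula in Eq.~\eqref{eq:Rspecial}.
For $j=2$ we use the expansion in Lemma~\ref{lem:T2}, which gives the last two formulas.

A contribution to $R_{2k;k,0}$ must start from the term $aF_a^{(2k)}$ of $T_{2k}F_a$ and lose exactly $2$ in height at each step.
By Lemma~\ref{lem:bracket}, such a step replaces $F_a^{(i)}*\iota(f)$ by $\gamma(i-1)\sum_b\frac baF_{a+b}^{(i-2)}*\iota(\omega_{-b}f)$.
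Therefore
\[
R_{2k;k,0}=(2k-1)!!\sum_{a_0,\dots,a_k\geq1}\ \prod_{i=0}^k\frac{a_i}{a_0+\dots+a_i}\ \omega_{a_0+\dots+a_k}\,\omega_{-a_0}\cdots\omega_{-a_k}.
\]
The sum of the product over all orderings of $a_0,\dots,a_k$ is $1$, by induction on $k$.
This gives $(2k-1)!!\,L_k$.
\end{proof}

\section{Eigenvectors and completeness}\label{sec:complete}

\subsection{String solutions}

Let $Z\subset\C^2\times\C^n/\mathfrak S_n$ be the support of $\mathcal M_n$, with coordinates $(\gamma,t,x)$.
It is Zariski closed, and its fiber over $(\gamma,t)$ is the support of the specialized module $\mathcal M_n(\gamma,t)$.
By Eq.~\eqref{eq:relations}, evaluation at an admissible solution of $\beta_1=\dots=\beta_n=0$ is well defined on $\mathcal M_n$.
It is nonzero, because $\Sh_n$ contains the constant function $1_n=F_1^{*n}/n!$.
So all admissible solutions lie in $Z$.

Let $Y\subset Z$ be the set of admissible solutions with $\det(\partial\beta_i/\partial x_j)\neq0$.
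It is a locally closed algebraic set of pure dimension $2$.
Its closure $\overline Y$ is the same in the Zariski and the usual topologies.

\begin{lemma}\label{lem:strings}
For each $\mu\in\partitions_n$, the point $(0,0,x^\mu)$ lies in $\overline Y$.
\end{lemma}
\begin{proof}
Fix a small $t\neq0$ and put $v(z)=z+tz^2$.
For $1\leq k\leq n$, let $c_k=-t(k^2-1)/12+O(t^2)$ be the small root of $c+tc^2+t(k^2-1)/12=0$.
Put $b_{k,r}=c_k+r-\frac{k+1}2$.
Then
\[
w_{k,r}:=\sum_{q=1}^rv(b_{k,q})=-\frac{r(k-r)}2+O(t)
\]
is nonzero for $1\leq r<k$, and $w_{k,k}=0$.
Moreover, $c_k-c_l\notin\frac12\Z$ for $k\neq l$.
This separation of strings of different lengths is the reason for introducing $t$.

Label the unknowns $x_{\alpha,r}$, where $1\leq\alpha\leq\ell(\mu)$ and $1\leq r\leq k=\mu_\alpha$.
Put $\gamma=\delta^2$ and change variables by
\[
x_{\alpha,1}=b_{k,1}+\delta\xi_\alpha,\qquad x_{\alpha,r+1}=x_{\alpha,r}+1+\delta^2\eta_{\alpha,r}.
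\]
For $\delta\neq0$, the equations are equivalent to the vanishing of $\sum_{q\leq r}\beta_{\alpha,q}$ for $r<k$, and of $\delta^{-1}\sum_{q\leq k}\beta_{\alpha,q}$.
In each of these sums the internal interactions cancel.
The sums extend holomorphically to $\delta=0$, provided that the $\eta_{\alpha,r}$ are nonzero and that strings of equal length have distinct $\xi_\alpha$.
Their values there are
\be\label{eq:limit}
w_{k,r}+\frac1{\eta_{\alpha,r}}\qquad\text{and}\qquad\kappa_k\xi_\alpha+\sum_{\substack{\alpha'\neq\alpha\\\mu_{\alpha'}=k}}\frac2{\xi_\alpha-\xi_{\alpha'}},\qquad\text{where }\kappa_k=k(1+2tc_k).
\ee
For the second expression we used that the residues of $\varphi$ between two strings of length $k$ add up to $2(k-1)-2k=-2$.

The zeros $\zeta_\alpha$ of a Hermite polynomial are real and distinct, and satisfy $\zeta_\alpha=\sum_{\alpha'\neq\alpha}(\zeta_\alpha-\zeta_{\alpha'})^{-1}$.
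For each $k$, take the Hermite polynomial whose degree is the multiplicity of $k$ in $\mu$.
Then the expressions~\eqref{eq:limit} vanish at
\[
\eta_{\alpha,r}=-1/w_{k,r},\qquad\xi_\alpha=\sqrt{-2/\kappa_k}\,\zeta_\alpha.
\]
Their Jacobian matrix is block diagonal.
The $\eta$-block is diagonal and invertible.
The $\xi$-block for length $k$ is $\kappa_k(1+\Lambda)$, where $\Lambda$ is the graph Laplacian with the positive weights $(\zeta_\alpha-\zeta_{\alpha'})^{-2}$, so it is invertible too.

The implicit function theorem gives nondegenerate solutions for small $\delta\neq0$, and they are admissible by construction.
Letting $\delta\to0$ and then $t\to0$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:free}
The map $\iota\colon\B_n[\gamma]\to\mathcal M_n/t\mathcal M_n$ is an isomorphism, and $Z\cap\{t=0\}\subset\overline Y$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:reduction}, $\dim\mathcal M_n(\gamma,0)\leq|\partitions_n|$ for all $\gamma\in\C$.
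In particular, $Z\cap\{t=0\}$ has finite fibers over the $\gamma$-line.
On the other hand, $\overline Y\cap\{t=0\}$ has dimension at least $1$ at each of its points.
By Lemma~\ref{lem:strings}, it contains an irreducible curve through each $(0,0,x^\mu)$.
On such a curve $\gamma$ is nonconstant, hence an open map.

The points $x^\mu$ are distinct.
So for all small $\gamma$, the fiber of $\overline Y$ over $(\gamma,0)$ has at least $|\partitions_n|$ points.
For these $\gamma$ it follows that $\dim\mathcal M_n(\gamma,0)=|\partitions_n|$, and that $Z$ and $\overline Y$ have the same fiber.
An element of the kernel of $\iota$ therefore vanishes at all small $\gamma$, so it is zero.

Thus $\mathcal M_n/t\mathcal M_n$ is free of finite rank over $\C[\gamma]$.
Each irreducible component of its support is then a curve which maps onto the $\gamma$-line.
Such a curve has infinitely many points in $\overline Y$, and so is contained in $\overline Y$.
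\end{proof}

\subsection{Proof of Theorems~\ref{thm:1} and~\ref{thm:2}}

Let $\epsilon\neq0$ and $\gamma=\epsilon^{-2}$.
Let $\iota_\epsilon\colon\B\to\Sh$ be the homomorphism $p_k\mapsto\epsilon kF_k$.
The $p_\mu$ are orthogonal, with $\langle p_\mu,p_\mu\rangle=\prod_aa^{m_a}m_a!$.
So the definition of $\Psi$ says that, for admissible $x$,
\be\label{eq:pairing}
\langle f,\Psi(x;\epsilon)\rangle=\iota_\epsilon(f)(x)\qquad(f\in\B_n).
\ee
By Propositions~\ref{prop:reduction} and~\ref{prop:free}, $\iota_\epsilon$ identifies $\B_n$ with $\mathcal M_n(\gamma,0)$, and multiplication by $T_j$ becomes
\be\label{eq:That}
\wh T_j=\sum_{2r+s\leq j}\epsilon^{-r-s}R_{j;r,s}\in\mathcal D[\epsilon^{-1}].
\ee
In particular the $\wh T_j$ commute with each other.

\begin{proposition}\label{prop:GT}
We have $\wh T_j=0$ for odd $j$.
The vector $p_1^n$ is cyclic in $\B_n$ for the $\wh T_j$.
There are polynomials $\mathcal E_k$ of the form~\eqref{eq:Ek} such that $\wh G_k=\mathcal E_k(\wh T_0,\wh T_2,\dots,\wh T_{2k})$.
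\end{proposition}
\begin{proof}
The reflection $x\mapsto-x$ fixes each $F_k$, as one sees by reversing paths.
It preserves $\Sh$, and also the span of the relations~\eqref{eq:relations} at $t=0$.
Hence it acts as the identity on $\mathcal M_n(\gamma,0)$.
Since it anticommutes with $T_j$ for odd $j$, these act by zero.

By Eqs.~\eqref{eq:Rspecial} and~\eqref{eq:That}, the operator $K_k=\epsilon^k\wh T_{2k}/(2k-1)!!$ has leading part $L_k$, and $K_0=L_0$.
So Lemma~\ref{lem:cyclic} applies and gives cyclicity.
The same equations give $\wh T_2=\frac1{12}(A-L_0)+\epsilon^{-1}C$, that is,
\[
\wh G_1=\epsilon\bigl(\wh T_2+\tfrac1{12}\wh T_0+\tfrac1{2880}\bigr).
\]

We next show that $K=[\wh T_j,\wh G_k]$ vanishes.
It belongs to $\mathcal D[\epsilon^{\pm1}]$ and commutes with $\wh G_1$.
If it is nonzero, then $K^{\rm top}$ is diagonal by Proposition~\ref{prop:centralizer}.
Let $P$ be a polynomial in the $T_i$ with complex coefficients, and let $\wh P$ be the same polynomial in the $\wh T_i$.
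Then $\operatorname{tr}_{\B_n}(K\wh P)=0$, because $\wh P$ commutes with $\wh T_j$.
As $\wh T_i=R_{i;0,0}+O(\epsilon^{-1})$, the top coefficient in $\epsilon$ gives
\[
\sum_{\mu\in\partitions_n}K^{\rm top}_{\mu\mu}\,P(x^\mu)=0.
\]
The $x^\mu$ are distinct and $P$ is arbitrary, so $K^{\rm top}=0$.
This is a contradiction.

Finally, let $k\geq1$.
By Lemma~\ref{lem:G}, $(\wh G_k-K_k)\e^{p_1}=f\e^{p_1}$, where $f$ is a combination of monomials of rank at most $k-1$.
By Lemma~\ref{lem:cyclic}, this equals $Q(K_0,\dots,K_{k-1})\e^{p_1}$ for a polynomial $Q$ over $\Q[\epsilon^{\pm1}]$.
The operator $\wh G_k-K_k-Q(K_0,\dots,K_{k-1})$ kills each $p_1^n$ and commutes with the $\wh T_j$.
By cyclicity it is zero.
For $k=0$ we take $\mathcal E_0=T_0-\frac1{24}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:2}]
By Proposition~\ref{prop:GT}, the module $\mathcal M_n(\gamma,0)$ is generated by $1_n$.
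It is therefore a quotient ring of $\C[x]^{\mathfrak S_n}$.
Its support is exactly the set of Bethe configurations at $\epsilon$.
One inclusion is Proposition~\ref{prop:free}, and the other holds because $Z$ is closed.
For each configuration $x$, let $\chi_x$ be the corresponding character of this ring.
A linear form on $\mathcal M_n(\gamma,0)$ is a common eigenvector for the transposes of the $T_j$ if and only if it is a nonzero multiple of some $\chi_x$.

The relations~\eqref{eq:Ek} are triangular, so the $\wh G_k$ and the $\wh T_j$ generate the same algebra.
This algebra consists of symmetric operators.
Consequently its common eigenspaces are exactly the lines $\C\Phi_x$, where
\[
\langle f,\Phi_x\rangle=\chi_x(\iota_\epsilon f)\qquad(f\in\B_n).
\]
These lines are distinct, and $\wh G_k\Phi_x=\mathcal E_k(x)\Phi_x$.
If $x$ is an admissible solution, then $\chi_x$ is evaluation of rational functions at $x$.
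In that case $\Phi_x=\Psi(x;\epsilon)$ by Eq.~\eqref{eq:pairing}, which proves Theorem~\ref{thm:1}.

Now let $x$ be any Bethe configuration.
The finitely generated module $\mathcal M_n/\mathcal O_n1_n$ has zero fiber at $(\gamma,0,x)$.
By Nakayama's lemma, it is killed by some $q\in\mathcal O_n$ with $q(\gamma,0,x)=1$.
Thus $q\,\iota(p_\mu)=q_\mu1_n$ in $\mathcal M_n$, for some $q_\mu\in\mathcal O_n$.
Evaluating along an approximating sequence, we get for large $r$
\[
\iota(p_\mu)(x^{(r)})=\frac{q_\mu}q\bigl(\epsilon_r^{-2},t_r,x^{(r)}\bigr)\longrightarrow q_\mu(\gamma,0,x)=\chi_x(\iota(p_\mu)).
\]
Hence $\Psi(x^{(r)};\epsilon_r)\to\Phi_x$, which proves parts (i) and (ii) of Theorem~\ref{thm:2}.
Part (iii) holds because all odd power sums of $x$ vanish.
\end{proof}

\begin{example}\label{ex:collision}
The reduction~\eqref{eq:step} gives
\[
\wh T_2\,\e^{p_1}=\frac{p_2}{2\epsilon}\e^{p_1},\qquad\wh T_4\,\e^{p_1}=\Bigl(\frac{p_3}{2\epsilon^2}+\frac{p_2}{8\epsilon}+\frac{p_1^2}{4\epsilon^2}\Bigr)\e^{p_1}.
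\]
The explicit form of $\wh G_2$ in~\cite{BR,BH} gives
\[
\bigl(\wh G_2-\langle1,\wh G_2\,1\rangle\bigr)\e^{p_1}=\Bigl(\frac{p_3}6+\frac{\epsilon p_2}8+\frac{p_1^2}4+\Bigl(\frac{\epsilon^2}{240}+\frac1{24}\Bigr)p_1\Bigr)\e^{p_1}.
\]
Comparing these yields the formula for $\mathcal E_2$ in Eq.~\eqref{eq:E12}.
For $n=4$ and $\epsilon^2=-6$, the vector
\[
p_1^4+\epsilon p_2p_1^2-\tfrac32p_2^2-2p_3p_1-\tfrac\epsilon2p_4
\]
spans an eigenspace of $\wh G_1$, and so is a common eigenvector.
Pairing it with $\wh T_2\e^{p_1}$ and $\wh T_4\e^{p_1}$ gives $T_2=1$ and $T_4=\frac14$.
Its configuration is therefore $(-\frac12,-\frac12,\frac12,\frac12)$.
Thus Theorem~\ref{thm:2} would be false with admissible solutions only.
\end{example}

\begin{remark}
The limits in Theorem~\ref{thm:2} can be computed algebraically.
Regard the polynomials $P_\mu$ of Lemma~\ref{lem:cyclic} as functions of $x$ through $K_k=\epsilon^kT_{2k}/(2k-1)!!$.
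Then, for every Bethe configuration,
\[
\Psi(x;\epsilon)=\epsilon^n\sum_{\mu\in\partitions_n}\frac{P_\mu(x)}{\langle p_\mu,p_\mu\rangle}\,p_\mu.
\]
\end{remark}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
For real $\epsilon$, the $\wh G_k$ are commuting real operators, symmetric for a positive definite form.
So $\B_n$ is the orthogonal sum of their common eigenspaces.
These are lines, by Theorem~\ref{thm:2} when $\epsilon\neq0$, and by Lemma~\ref{lem:cyclic} applied to the $\wh G_k(0)$ when $\epsilon=0$.
Hence, at any given real point, some finite linear combination of the $\wh G_k$ has simple spectrum on $\B_n$.
Its eigenspaces vary analytically near that point.
Its discriminant is a nonzero polynomial in $\epsilon$, so its spectrum is simple for all but finitely many complex $\epsilon$.
Eigenvectors of a symmetric operator with distinct eigenvalues are orthogonal, and Theorem~\ref{thm:2} completes the proof.
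\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
Filter $\mathcal A_n$ by $\deg\epsilon=1$ and $\deg\wh G_k=k$, and filter $\B_n[\epsilon]$ by $\deg(\epsilon^jp_\mu)=j+\rk\mu$.
By Lemma~\ref{lem:G} the action respects these filtrations.
For $\mu\in\partitions_n$ put $\wh G_{[\mu]}=\prod_{\mu_i\geq2}\wh G_{\mu_i-1}$.
By Eq.~\eqref{eq:triangular}, $\wh G_{[\mu]}p_1^n$ is a nonzero constant multiple of $p_\mu$ plus lower monomials, and it has degree at most $\rk\mu$.
So the vectors $\epsilon^j\wh G_{[\mu]}p_1^n$ with $j+\rk\mu\leq w$ are a basis of the part of $\B_n[\epsilon]$ of degree at most $w$.

It follows that $K\mapsto Kp_1^n$ is a filtered isomorphism $\mathcal A_n\to\B_n[\epsilon]$.
Hence the Rees algebra of $\mathcal A_n$ is a free graded module over that of $\C[\epsilon]$, with generators in the degrees $\rk\mu$.
Its $\operatorname{Proj}$ is a curve $\Sigma_n$ with a finite flat map $\varpi$ to $\mathbb P^1$, and
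\[
\varpi_*\mathcal O_{\Sigma_n}\cong\bigoplus_{\mu\in\partitions_n}\mathcal O_{\mathbb P^1}(-\rk\mu).
\]
Only $\mu=(1^n)$ has rank zero, so $\Sigma_n$ is connected.
Its arithmetic genus is $1-\sum_\mu(1-\rk\mu)=g_n$.
A nilpotent element of $\mathcal A_n$ vanishes at every real $\epsilon$, where the algebra is diagonalizable.
Thus $\mathcal A_n$, its Rees algebra and $\Sigma_n$ are reduced.

For a reduced connected projective curve, the geometric genera of the components add up to at most the arithmetic genus.
Each component of the curve~\eqref{eq:curves} is the image of a component of $\operatorname{Spec}\mathcal A_n$, and the inequality follows.
If the determinant is irreducible, then $\wh G_k$ generates a field of degree $|\partitions_n|$ over $\C(\epsilon)$, which must be all of $\mathcal A_n\otimes_{\C[\epsilon]}\C(\epsilon)$.
Then $\Sigma_n$ is irreducible and birational to the curve~\eqref{eq:curves}.
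Its geometric and arithmetic genera agree exactly when it is smooth.
\end{proof}

\section{Norms of the eigenvectors}\label{sec:norm}

\subsection{An identity for sums over trees}

Write $\varphi(z)=\sum_{c\in\Z}\alpha_c/(z-c)$, so that $\alpha_{\pm1}=1$, $\alpha_0=-2$, and all other $\alpha_c$ vanish.
For two sets of variables $x$ and $y$ put
\[
\theta_{ij}=\theta_{ji}=\sum_c\frac{\alpha_c}{(x_j-x_i-c)(y_j-y_i-c)},\qquad\Theta_k(x,y)=\sum_{\mathsf T}\prod_{\{i,j\}\in\mathsf T}\theta_{ij},
\]
where $\mathsf T$ runs over the trees with vertex set $\{1,\dots,k\}$.

\begin{lemma}\label{lem:trees}
We have $\sum_{\sigma\in\mathfrak S_k}\Theta_k(x,\sigma y)=F_k(x)F_k(y)$.
\end{lemma}
\begin{proof}
As functions of $x$, both sides are symmetric.
Both are linear combinations of the fractions
\[
\prod_{\{i,j\}\in\mathsf T}\frac1{(x_j-c_j)-(x_i-c_i)},
\]
where $\mathsf T$ is a tree and $c\in\Z^k$ has $c_1=0$.
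Let $\Res_c$ denote the successive residues at $x_j=x_1+c_j$, for $j=2,\dots,k$.
It takes the value $\pm1$ on a fraction with shifts $c$ in which each vertex $j\geq2$ is joined to exactly one smaller vertex.
It vanishes on all other fractions.

We claim that a symmetric combination of these fractions is determined by its residues $\Res_c$.
Root the trees at $1$, and apply
\[
\frac1{(u-z)(v-z)}=\frac1{(u-z)(v-u)}+\frac1{(v-z)(u-v)}
\]
at any vertex with at least two children.
This increases the sum of the depths of the vertices, so after finitely many steps only paths starting at $1$ remain.
In such an expansion, $\Res_c$ extracts the coefficient of the path $1,2,\dots,k$ with shifts $c$.
Symmetry then determines the other coefficients, which proves the claim.

With $z_j=y_j-c_j$, we have
\be\label{eq:res}
\Res_c\Theta_k(x,y)=\prod_{j=2}^k\sum_{i<j}\frac{\alpha_{c_j-c_i}}{z_j-z_i}.
\ee
Suppose first that, for every $j$, the numbers $c_1,\dots,c_j$ are $j$ consecutive integers in some order.
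Put $\varsigma=(-1)^{\#\{j\,:\,c_j<0\}}$.
Then $\Res_cF_k(x)=\varsigma$.
Each sum in Eq.~\eqref{eq:res} has one nonzero term, and the product is $\varsigma$ times one summand of $F_k(y)$.
After symmetrizing in $y$, the two sides of the lemma have the same residue.

Otherwise $\Res_cF_k(x)=0$.
Let $j$ be the first index at which the condition fails.
If $c_j$ differs from $c_1,\dots,c_{j-1}$, then it is at distance at least $2$ from them, and the $j$th factor in Eq.~\eqref{eq:res} vanishes.

It remains to treat the case $c_j=c_i$ with $i<j$.
Let $q(z)=\prod(z-z_m)$, the product being over $m<j$ with $|c_m-c_i|=1$.
Then $\deg q\leq2$.
Up to a factor independent of $z_i$ and $z_j$, the product of the factors with index at most $j$ is
\[
\frac1{q(z_i)q(z_j)}\Bigl(q'(z_j)-\frac{2q(z_j)}{z_j-z_i}\Bigr).
\]
This is antisymmetric in $z_i,z_j$, because $q'(u)+q'(v)=2\frac{q(u)-q(v)}{u-v}$ when $\deg q\leq2$.
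The later factors are symmetric in $z_i,z_j$, since $c_i=c_j$.
So the symmetrization of Eq.~\eqref{eq:res} in $y$ is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:3}}

Let $\Gamma(x,y)$ be the $n\times n$ matrix with $\Gamma_{ij}=-\theta_{ij}$ for $i\neq j$, and $\Gamma_{ii}=\epsilon^2+\sum_{j\neq i}\theta_{ij}$.
The following formula does not require the Bethe equations.

\begin{proposition}\label{prop:offshell}
For all admissible $x,y\in\C^n$,
\be\label{eq:offshell}
\langle\Psi(x;\epsilon),\Psi(y;\epsilon)\rangle=\sum_{\sigma\in\mathfrak S_n}\det\Gamma(x,\sigma y).
\ee
\end{proposition}
\begin{proof}
The matrix-tree theorem, in its version for rooted forests, gives
\[
\det\Gamma(x,y)=\sum_\pi\prod_{I\in\pi}\epsilon^2|I|\,\Theta_{|I|}(x_I,y_I).
\]
Fix $\pi$ and sum over the permutations of $y$, first within each block.
By Lemma~\ref{lem:trees}, the result is
\[
\prod_{I\in\pi}\epsilon F_{|I|}(x_I)\cdot\iota_\epsilon\Bigl(\prod_{I\in\pi}p_{|I|}\Bigr)(y).
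\]
Now sum over $\pi$ and apply Eq.~\eqref{eq:pairing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $b_i(x)=\epsilon^2x_i-\sum_{j\neq i}\varphi(x_i-x_j)$.
By the definition of $\theta_{ij}$,
\[
b(x)-b(y)=\Gamma(x,y)\,(x-y),
\]
and $\Gamma(x,x)$ is the Jacobian matrix of $b$.
Let $x$ be an admissible solution and $\sigma\neq\mathrm{id}$.
Then $b(x)=b(\sigma x)=0$ and $x\neq\sigma x$, so $\det\Gamma(x,\sigma x)=0$.
Thus, for $y=x$, only the term $\det\Gamma(x,x)$ remains in Eq.~\eqref{eq:offshell}.
\end{proof}

\end{document}
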